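# Fixed-mass, focusing and Coulomb Gibbs measures from the Bose gas in two and three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the canonical Gibbs state of the interacting Bose gas on $\mathbb T^2$ and $\mathbb T^3$ converges to the Hartree Gibbs measure conditioned on its renormalised mass. The interaction may be singular and attractive. In three dimensions we reach the Coulomb potential, with arbitrary repulsive coupling or small attractive coupling, and we show that convergence fails for large attractive coupling. As consequences we derive Bourgain's focusing measures with a sharp mass cut-off, and the grand-canonical three-dimensional Coulomb and Yukawa measures.

## 1. Introduction

### 1.1 Previous results

*Repulsive grand-canonical gases.* For $d=2,3$ and bounded potentials of positive type, the classical field limit is due to Lewin–Nam–Rougerie [LNR] and Fröhlich–Knowles–Schlein–Sohinger [FKSS2], following [FKSS1]. Potentials of shrinking range are treated in [FKSS3, NZZ1, Li].

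Less is known for a fixed singular potential. Sohinger [So] treats a modified Gibbs state, and in $d=3$ requires $w\in L^q$ with $q>3$, which excludes the Coulomb potential. For the true Gibbs state, Nam–Zhu–Zhu [NZZ2] treat $\hat w(k)=\langle k\rangle^{-\alpha}$ in $d=2$, for $3/2<\alpha\le2$.

*Canonical ensembles.* Dinh and Rougerie [DR] treat $d=1$. They leave open the case $d\ge2$, where the mass is infinite, even for repulsive interactions.

*Attractive interactions.* The existing derivations [RS, DR, LNZ, FR] are one-dimensional, and [FR] notes that its method does not cover mass renormalisation. The classical measures do exist in higher dimensions. Bourgain [B] constructed them for $|\hat w(k)|\lesssim\langle k\rangle^{-\alpha}$, with $\alpha>0$ if $d=2$ and $\alpha>2$ if $d=3$. Oh–Okamoto–Tolomeo [OOT] found a phase transition in the coupling at $d=3$, $\alpha=2$.

### 1.2 Setting

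Let $d\in\{2,3\}$, and give $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ its normalised measure. Put $\beta=2$ if $d=3$, and fix any $\beta\in(0,1]$ if $d=2$.

Call $w$ *admissible* if it is real, even, has mean zero, belongs to $L^q$ for some $q>d/2$, and satisfies
$$[w]:=\sup_k|k|^\beta|\hat w(k)|<\infty .$$
Mean zero is no restriction at fixed particle number. With $x_\pm=\max(\pm x,0)$, set
$$\sigma(w)=\limsup_{|k|\to\infty}|k|^2\hat w(k)_-\quad(d=3),\qquad \sigma(w)=0\quad(d=2).$$

**The quantum model.** For an inverse temperature $\varepsilon>0$, let $c_0=0$ and
$$c_p=\frac{\varepsilon}{e^{\varepsilon|p|^2}-1}\ \ (p\neq0),\qquad \varrho=\sum_pc_p,\qquad b_k=\sum_pc_pc_{p+k},\qquad Z_+=\prod_{p\ne0}(1-e^{-\varepsilon|p|^2})^{-1}.$$
On $L^2_{\rm sym}(\mathbb T^{dN})$ define
$$T=-\varepsilon\sum_i\Delta_i,\qquad V[w]=\varepsilon^2\sum_{i<j}w(x_i-x_j),\qquad W[w]=V[w]-E[w],$$
where $E[w]=\frac12\sum_k\hat w(k)b_k$ is a constant. Put $m_N=\varepsilon N-\varrho$ and
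$$G_N^{(n)}=\frac{\varepsilon^nN!}{(N-n)!\,Z_+}\operatorname{Tr}_{n+1,\dots,N}e^{-T-W[w]},\qquad \mathcal Z_N(w)=G_N^{(0)},$$
with $G_N^{(n)}=0$ for $n>N$. Thus $G_N^{(n)}/\mathcal Z_N(w)$ is the rescaled $n$-particle density matrix of the canonical Gibbs state.

**The classical model.** Let $g_p$ be independent standard complex Gaussians, and let $\theta$ be an independent uniform angle. For $m\in\mathbb R$ put
$$v^0=\sum_{p\ne0}\frac{g_p}{|p|}e^{ip\cdot x},\qquad M^0=\sum_{p\neq0}\frac{|g_p|^2-1}{|p|^2},\qquad u^0=e^{i\theta}(m-M^0)_+^{1/2}+v^0 .$$
Let $\nu_m$ be the unnormalised law of $u^0$ on the event $\Omega^0=\{M^0\le m\}$.

Under $\nu_m$ the renormalised mass $|u_0|^2+M^0$ equals $m$. Moreover, $\int\nu_m\,dm$ is the product of $d^2u_0/\pi$ with the law of $v^0$. Hence $\int e^{-m}\nu_m\,dm$ is proportional to the Gaussian measure with covariance $(1-\Delta)^{-1}$. So $\nu_m$ is, up to normalisation, that free field conditioned on its renormalised mass.

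Let $\rho_k(u)=\sum_p\bar u_pu_{p+k}$, and define $b_k^0$ as $b_k$ with $|p|^{-2}$ in place of $c_p$ for $p\ne0$. Set
$$\mathcal W_R(u)=\frac12\sum_{0<|k|\le R}\hat w(k)\big(|\rho_k(u)|^2-b^0_k\big),\qquad \mathcal W=\lim_{R\to\infty}\mathcal W_R .$$
The limit exists in $L^2(\nu_m)$ by Lemma 2. Finally define, through its Fourier matrix elements,
$$G^{(n)}(m)=\int|u^{\otimes n}\rangle\langle u^{\otimes n}|\,e^{-\mathcal W(u)}\,d\nu_m(u).$$

### 1.3 New results

**Theorem 1 (canonical ensemble).** *There is $\sigma_*>0$ with the following property. Let $w$ be admissible with $\sigma(w)<\sigma_*$, and let $\varepsilon\to0$ with $m_N\to m\in\mathbb R$. Then $e^{-\mathcal W}\in L^2(\nu_m)$, $G^{(0)}(m)>0$, and for every $n\ge0$,*
$$\|G_N^{(n)}-G^{(n)}(m)\|_{\rm HS}\to0 .$$
*In particular, the relative partition function and all rescaled reduced density matrices converge.*

No smallness or sign condition is imposed if $d=2$, or if $d=3$ and $\hat w(k)=o(|k|^{-2})$. The Coulomb potential $\hat w(k)=g|k|^{-2}$ is covered for every $g>-\sigma_*$.

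**Theorem 2 (grand-canonical ensembles).** *Let $w$ be as in Theorem 1, let $\chi\ge0$ be continuous almost everywhere, and let $t_\varepsilon\to0$. Assume one of the following.*

1. *$\chi(m)\le Ce^{C|m|}1_{m\le K}$ for some $C,K$.*
2. *$\chi(m)\le Ce^{-cm^2}$ with $c>0$, and $\hat w(k)=g(\mu^2+|k|^2)^{-\alpha/2}$ for $k\neq0$. Here $g>0$, $\mu\ge0$, and $\alpha>0$ if $d=2$, $\alpha\ge2$ if $d=3$.*

*Then, for every $n\geq0$, in Hilbert–Schmidt norm,*
$$\varepsilon\sum_{N\ge0}\chi(m_N+t_\varepsilon)\,G_N^{(n)}\to\int\chi(m)\,G^{(n)}(m)\,dm .$$

Case 1 derives the focusing measures with a sharp cut-off on the Wick-ordered mass, throughout Bourgain's range and at the critical exponent.

Case 2, with $-\log\chi$ quadratic, is the usual grand-canonical state without cut-off. The weight $\chi$ encodes the chemical potential and the mean of the potential. This case gives the three-dimensional Coulomb and Yukawa gases. In $d=2$ it extends [NZZ2] from $\alpha>3/2$ to all $\alpha>0$.

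**Theorem 3 (collapse).** *Let $d=3$, $m_N\to m$, and $\hat w(k)=-g|k|^{-\alpha}$ for $k\ne0$, with $g>0$. If $3/2<\alpha<2$, or if $\alpha=2$ and $g$ is large, then $\mathcal Z_N(w)\ge e^{N}$ for small $\varepsilon$.*

Thus, for attractive potentials in $d=3$, the exponent $2$ and a smallness condition are both necessary in Theorem 1. We do not determine the critical coupling.

### 1.4 Method

We use the main idea of Farhat and Rout [FR]. They identify the limit of the *sharply truncated free state*, and reduce all interacting terms to it by a *commutator estimate* for the imaginary-time evolution. This avoids both Wick diagrams and smoothness of the cut-off.

The idea applies here because the free canonical state, which has no Wick theorem, is exactly a sharply truncated free state of the nonzero modes (Lemma 1). Lemma 7 is our commutator estimate.

In [FR] the truncated interaction is uniformly bounded, so the Duhamel series converges. That fails here. We resum the series by the Feynman–Kac formula and prove a uniform stability bound (Proposition 6), which is the main new estimate.

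### 1.5 Conventions and standard tools

Constants $C_0$ depend only on $d$ and $\beta$. Constants $C,c$ may depend on other fixed parameters, but never on $\varepsilon$ or $N$. We always take $\varepsilon$ small, and we write
$$N_*=\varrho/\varepsilon,\qquad \kappa=\varepsilon^{\beta/2}\varrho^2,\qquad m_+=(m_N)_+ .$$
We have $c_p\le|p|^{-2}$, $c_p\to|p|^{-2}$ and $\sum_kb_k=\varrho^2$. Comparison with integrals gives, for $k\ne0$:

- if $d=3$, then $\varrho\asymp\varepsilon^{-1/2}$, $\kappa\le C_0$ and $b_k\le C_0|k|^{-1}$;
- if $d=2$, then $\varrho\asymp\log(1/\varepsilon)$, $\kappa\to0$ and $b_k\le C_0|k|^{-2}\log(2+|k|)$.

Consequently,
$$\sum_{|k|>L/\sqrt\varepsilon}|\hat w(k)|b_k\le[w]L^{-\beta}\kappa,\qquad |E[w]|\le C_0[w]\log(1/\varepsilon).\tag{1}$$

Besides Gaussian hypercontractivity and the Gaussian Poincaré inequality, we use three known results.

* **Talagrand's inequality [T].** Suppose the law of $(g_p')$ has relative entropy $H$ with respect to that of $(g_p)$. Then there is a coupling with $\mathbb E\sum_p|g_p-g_p'|^2\le2H$.

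* **Khasminskii's lemma** (see [Si]). Let $I=\int_0^1U(t,\omega(t))\,dt$, where $U\ge0$ and $\omega$ is a Markov process. Suppose the expected remaining integral is at most $1/2$ from every starting time and point. Then $\mathbb EI^n\le n!\,2^{1-n}\mathbb EI$, so $\mathbb Ee^I\le1+2\mathbb EI$.

* **A product estimate.** Put $s=3/4$ if $d=3$, and $s=\beta/2$ if $d=2$. The fractional Leibniz rule (see [GKO]), Sobolev embedding and duality give
$$\|fh\|_{H^{-s}}\le C_0\|f\|_{W^{-s,d/s}}\|h\|_{H^s}.\tag{2}$$

## 2. The free gas

Let $v=\sum_p\sqrt{c_p}\,g_pe^{ip\cdot x}$ and $M=\|v\|_2^2-\varrho$. Independently, let $\tau/\varepsilon$ be a sum of $N+1$ independent standard exponential variables. Define
$$\zeta=\tau-\varepsilon N,\qquad \Omega=\{\|v\|_2^2\le\tau\}=\{M\le m_N+\zeta\},\qquad\pi_N=\mathbb P(\Omega),$$
$$u=e^{i\theta}(\tau-\|v\|_2^2)_+^{1/2}+v,\qquad\psi=u/\sqrt\tau .$$
On $\Omega$ we have $\|\psi\|_2=1$. Also $\|\zeta\|_{L^r}\le C_r\varepsilon\sqrt{N+1}$.

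The next lemma combines the removal of the zero mode, as in [LNSS], with the Gaussian representation of free bosons, as in [Ma].

**Lemma 1.** $\;e^{-T}=Z_+\,\mathbb E\big[1_\Omega|\psi^{\otimes N}\rangle\langle\psi^{\otimes N}|\big]$.

*Proof.* By phase invariance, both sides are diagonal in the occupation number basis $(n_p)$. The density of $\tau$ is $\tau^Ne^{-\tau/\varepsilon}/(N!\,\varepsilon^{N+1})$. Substituting $t=\tau-\|v\|_2^2$, the diagonal element of the expectation becomes
$$\varepsilon^{-N-1}\int_0^\infty\frac{t^{n_0}}{n_0!}e^{-t/\varepsilon}dt\;\prod_{p\ne0}\mathbb E\Big[\frac{|v_p|^{2n_p}}{n_p!}e^{-|v_p|^2/\varepsilon}\Big]=\prod_{p\ne0}(1-e^{-\varepsilon|p|^2})e^{-\varepsilon|p|^2n_p}.\qquad\square$$

For $f$ of mean zero and every finite $r$, hypercontractivity gives
$$\big\|\|v\|_{W^{-s,d/s}}\big\|_{L^r}\le C_r,\qquad\big\|\|f*|v|^2\|_{H^s}\big\|_{L^r}^2\le C_r\sum_k|k|^{2s}|\hat f(k)|^2b_k^0 .\tag{3}$$
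By our choice of $s$, the sum $\sum_{k\neq0}|k|^{2s-2\beta}b_k^0$ is finite.

**Lemma 2.** *Let $m_N\to m$, and let $w$ be admissible.*

*(a) $\mathbb P(\Omega^0)>0$. In every $L^r$ with $r<\infty$, we have $1_\Omega\to1_{\Omega^0}$, $u_p\to u_p^0$, and $\rho_k(u)\to\rho_k(u^0)$ for $k\ne0$.*

*(b) If $F_\varepsilon\to F$ in $L^2(\mathbb P)$, then in Hilbert–Schmidt norm*
$$\mathbb E\big[1_\Omega F_\varepsilon|u^{\otimes n}\rangle\langle u^{\otimes n}|\big]\to\mathbb E\big[1_{\Omega^0}F|(u^0)^{\otimes n}\rangle\langle(u^0)^{\otimes n}|\big].$$
*The limit has norm at most $C\|F\|_{L^2}$.*

*(c) There are numbers $o_R$, tending to $0$ as $R\to\infty$, such that for all $R'>R$ and small $\varepsilon$,*
$$\Big\|\sum_{R<|k|\le R'}\hat w(k)\big(|\rho_k(u)|^2-b_k\big)\Big\|_{L^2}\le o_R .$$
*The same holds for $u^0$ and $b_k^0$.*

*Proof.* (a) Since $\sum_{p\neq0}|p|^{-4}<\infty$, we have $M\to M^0$ and $\rho_k(v)\to\rho_k(v^0)$ in $L^2$, hence in every $L^r$. Also $\zeta\to0$, the law of $M^0$ has no atoms, and
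$$\rho_k(u)=\rho_k(v)+\bar u_0v_k+u_0\bar v_{-k}.\tag{4}$$
This proves the convergence.

For positivity, choose $R$ such that $\sum_{0<|p|\le R}|p|^{-2}\ge|m|+2$ and the part of $M^0$ with $|p|>R$ has variance at most $1/2$. With positive probability, this part and the independent variable $\sum_{|p|\le R}|v_p^0|^2$ are both at most $1$. Then $M^0\le m$.

(b) Let primes denote an independent copy, taken at parameter $\varepsilon'$. The Hilbert–Schmidt inner product of the operators at $\varepsilon$ and $\varepsilon'$ is
$$\mathbb E\,\mathbb E'\big[1_\Omega1_{\Omega'}\overline{F_\varepsilon}F'_{\varepsilon'}|\langle u,u'\rangle|^{2n}\big].\tag{5}$$
As $\varepsilon,\varepsilon'\to0$, the variable $\langle u,u'\rangle$ converges in every $L^r$, again because $\sum|p|^{-4}<\infty$. So the operators form a Cauchy family. Their Fourier matrix elements identify the limit. Cauchy–Schwarz in (5) gives the bound.

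(c) By (4), replacing $u$ with $v$ costs at most $C\sum_{|k|>R}|k|^{-\beta}(\sqrt{b_kc_k}+c_k)$, which tends to zero uniformly in $\varepsilon$.

Let $f$ be the part of $w$ with $R<|k|\le R'$, and let $Q=\sum\hat f(k)|\rho_k(v)|^2$. Then $\mathbb EQ=\sum\hat f(k)b_k$ and $\partial Q/\partial\bar v=2(f*|v|^2)v$. The Poincaré inequality, (2) and (3) give
$$\operatorname{Var}Q\le C\,\mathbb E\|(f*|v|^2)v\|_{H^{-1}}^2\le C\sum_{|k|>R}|k|^{2s-2\beta}b_k^0 .$$
For $u^0$, let $\varepsilon\to0$ and use (a). $\square$

For a Hilbert–Schmidt operator $J$ on $L^2(\mathbb T^{dn})$, put
$$\Theta(J)=\varepsilon^n\sum_{i_1,\dots,i_n\text{ distinct}}J_{i_1\dots i_n},\qquad A_N=\sup_{\|J\|_{\rm HS}\le1}Z_+^{-1/2}\|\Theta(J)e^{-T/2}\|_{\rm HS}.$$
Then $\operatorname{Tr}(JG_N^{(n)})=Z_+^{-1}\operatorname{Tr}(\Theta(J)e^{-T-W[w]})$.

**Lemma 3.** *For all $N$, we have $A_N\le C\pi_N^{1/4}(1+m_+)^n$. For every $\lambda>0$, we have $\pi_N\le C_\lambda e^{\lambda m_N}$ when $m_N\le0$.*

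*Proof.* Multiplying the density of $\tau$ by $\varepsilon^l\tau^{-l}N!/(N-l)!$ gives the corresponding density for $N-l$ particles. So by Lemma 1, when $w=0$, the operator $G_N^{(l)}$ equals $\mathbb E[1_\Omega|u^{\otimes l}\rangle\langle u^{\otimes l}|]$ computed with $N-l$ in place of $N$. By (5) and $\pi_{N-l}\le\pi_N$, its Hilbert–Schmidt norm is at most $C\pi_N^{1/2}(1+m_+)^l$.

Now group the terms of $\Theta(J)^*\Theta(J)$ according to which indices coincide. This gives a bounded number of terms $\varepsilon^{2n-l}\Theta(J')$, where $J'$ acts on $l\le2n$ particles. Each kernel $J'$ is a contraction of the kernels of $J^*$ and $J$, so $\|J'\|_{\rm HS}\le\|J\|_{\rm HS}^2$. The first bound follows.

For the second, $\pi_N\le e^{\lambda m_N}\,\mathbb Ee^{-\lambda M}\,\mathbb Ee^{\lambda\zeta}$. Here $\mathbb Ee^{-\lambda M}\le\exp(\frac{\lambda^2}2\sum c_p^2)$, and $\mathbb Ee^{\lambda\zeta}\le C_\lambda$ because $\varepsilon^2N\le\varepsilon\varrho\le C_0$. $\square$

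### The path measure

Let $\mathbb W_{X,Y}$ be the unnormalised bridge measure of the semigroup $e^{-tT}$ on $\mathbb T^{dN}$, for $0\le t\le1$. Put
$$\mathbf M=\frac1{Z_+N!}\sum_{\mathfrak s\in S_N}\int dX\;\mathbb W_{X,\mathfrak sX}.$$
This measure has mass $\pi_N\le1$. It is invariant under relabelling of the particles and under time reversal. Potentials in $L^q$ with $q>d/2$ are in the Kato class, so the Feynman–Kac formula [Si] and Cauchy–Schwarz give
$$\mathcal Z_N(w)=\mathbf M\big[e^{-\int_0^1W[w](\omega(t))dt}\big],\qquad\mathcal Z_N(w_1+w_2)^2\le\mathcal Z_N(2w_1)\mathcal Z_N(2w_2),\tag{6}$$
$$\mathbf M\big[e^{-\int_0^{1/2}W[w](\omega(t))dt}\big]=Z_+^{-1}\operatorname{Tr}\big(e^{-(T+W[w])/2}e^{-T/2}\big)\le\mathcal Z_N(w)^{1/2}.\tag{7}$$

On $\Omega$, let $X=(X_1,\dots,X_N)$ consist of conditionally independent points with density $|\psi|^2$. By Lemma 1, for each $t$,
$$\mathbf M[F(\omega(t))]=\mathbb E[1_\Omega F(X)].\tag{8}$$

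Put $r_k(X)=\varepsilon\sum_je^{-ik\cdot X_j}$ and
$$\eta_k=r_k-\rho_k(u)=\big(r_k-\varepsilon N\rho_k(\psi)\big)-\zeta\rho_k(\psi).\tag{9}$$
The bracket is a sum of conditionally independent centred variables bounded by $2\varepsilon$, and $|\rho_k(\psi)|\le1$. For a trigonometric polynomial $f$,
$$W[f]=\frac12\sum_k\hat f(k)\big(|r_k|^2-b_k\big)-\frac{\varepsilon^2N}2\sum_k\hat f(k).\tag{10}$$

## 3. Stability

We split the potential at the thermal wavelength $\sqrt\varepsilon$.

### 3.1 Short distances

For real even $f,B\in L^q$ with $q>d/2$,
$$|\hat f|\le\hat B\quad\Longrightarrow\quad\operatorname{Tr}e^{-T-V[f]}\le\operatorname{Tr}e^{-T+V[B]}.\tag{11}$$
Indeed, in the occupation number basis $T$ is diagonal, and the entries of $V[B]$ dominate the absolute values of those of $V[f]$. The Lie product formula proves (11) for compressions to finitely many basis vectors. The basis spans a form core, so the traces of the compressions converge by the min–max principle.

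For $L\ge1$, define $B_L$ by $\hat B_L(k)=(|k|^2+L^2/\varepsilon)^{-\beta/2}$. Note that
$$|k|^{-\beta}1_{|k|>L/\sqrt\varepsilon}\le2\hat B_L(k).\tag{12}$$

**Lemma 4.** *There are $\gamma,\delta_0>0$, depending only on $d$ and $\beta$, such that for $b\ge0$ with $b\kappa L^{-\gamma}\le\delta_0$ and for $1\le N\le2N_*$,*
$$Z_+^{-1}\operatorname{Tr}e^{-T+V[bB_L]}\le C_0(1+N_*/N).$$

*Proof. Step 1: a kernel bound.* Let $\mathsf p_t$ be the kernel of $e^{t\Delta}$ on $\mathbb T^d$. Then
$$B_L=\frac{\varepsilon^{\beta/2}}{\Gamma(\beta/2)}\int_0^\infty r^{\beta/2-1}e^{-L^2r}\mathsf p_{\varepsilon r}\,dr\ge0 .$$
Define $K=\varepsilon^{d/2}\big(\mathsf p_\varepsilon+\int_1^\infty e^{-r/2}\mathsf p_{\varepsilon r}\,dr\big)$. Then $0\le K\le C_0$ and $\int K\le C_0\varepsilon^{d/2}$.

Fix $a\in(\frac{d-\beta}2,1)$ and put $\gamma=2a+\beta-d>0$. Since $\mathsf p_t\le(t'/t)^{d/2}\mathsf p_{t'}$ for $t\le t'$, we have
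$$\mathsf p_{\varepsilon(r+t)}\le C_0t^{-a}r^{a-d/2}\mathsf p_{\varepsilon(1+t)}\qquad(0<r,t\le1).$$
For $r\ge1$ we use $r^{\beta/2-1}e^{-L^2r}\le e^{-L^2/2}e^{-r/2}$. Integrating in $r$ gives
$$\mathsf p_{\varepsilon t}*B_L\le C_0L^{-\gamma}\varepsilon^{(\beta-d)/2}t^{-a}\,\mathsf p_{\varepsilon t}*K\qquad(0<t\le1).\tag{13}$$

Put $\delta=bL^{-\gamma}\varepsilon^{2+(\beta-d)/2}N_*$. The hypothesis says that $\delta\varepsilon^{d/2}N_*\le\delta_0$. Since $\varepsilon^{d/2}N_*$ is bounded below, also $\delta\le C_0\delta_0$.

*Step 2: a tagged particle.* Let
$$I_{ij}=\frac{\varepsilon^2Nb}2\int_0^1B_L(\omega_i(t)-\omega_j(t))\,dt .$$
The Feynman–Kac exponent is $N^{-1}\sum_i\sum_{j\ne i}I_{ij}$. By convexity and relabelling, the quantity to be estimated is at most $\mathbf M[\exp\sum_{j\ge2}I_{1j}]$.

Let $\mathcal G$ be generated by the permutation, the path $\omega_1$, and the endpoints and winding numbers of the other paths. Given $\mathcal G$, those paths are independent Brownian bridges. Restarted at time $t_0$, such a bridge is distributed at time $t$ according to a translate of $\mathsf p_{\varepsilon t'}$, where $t'=(t-t_0)(1-t)/(1-t_0)$.

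Since $a<1$, (13) bounds the expected remainder of $I_{1j}$ by $C_0\delta$, which is at most $1/2$ for small $\delta_0$. Khasminskii's lemma and a second use of (13) give
$$\mathbf M\big[e^{\sum_jI_{1j}}\,\big|\,\mathcal G\big]\le\exp\Big(C_0\delta\,\mathbf M\Big[\int_0^1\sum_{j\ge2}\frac{K(\omega_1(t)-\omega_j(t))}{(t(1-t))^a}\,dt\,\Big|\,\mathcal G\Big]\Big).$$
Apply Jensen's inequality to the conditional expectation and to the time integral. By (8), and since $e^{C_0\delta K}-1\lesssim\delta K$, we obtain the bound
$$\mathbb E\big[1_\Omega e^{C_0\delta\sum_{j\ge2}K(X_1-X_j)}\big]\le\mathbb E\Big[1_\Omega\int|\psi(x)|^2e^{C_0\delta N(K*|\psi|^2)(x)}dx\Big].\tag{14}$$

*Step 3: the static estimate.* The event $\{\tau<\varepsilon N/2\}$ has probability at most $e^{-cN}$. Its contribution to (14) is at most $e^{C_0\delta N-cN}\le1$.

On the rest of $\Omega$ we have $|\psi|^2\le2+4|v|^2/(\varepsilon N)$. For every $x$, the variable $|v(x)|^2/\varrho$ is standard exponential. Apply Cauchy–Schwarz, and then Jensen's inequality for the probability density $K/\int K$. This bounds the remaining contribution by
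$$C_0\Big(1+\frac\varrho{\varepsilon N}\Big)\Big(\mathbb E\exp\big(C_0\delta\varepsilon^{d/2}N_*|v(0)|^2/\varrho\big)\Big)^{1/2}.$$
The last factor is bounded if $\delta_0$ is small. $\square$

### 3.2 Long distances

Put $j=3$ if $d=3$, and $j=2+2/\beta$ if $d=2$. The treatment of the Gaussian field below adapts the classical variational argument of [BG, OOT]. Here we must also control the fluctuations of the particles and of $\tau$.

**Lemma 5.** *There is $\sigma_0>0$ with the following property. Let $w$ be admissible with $\sigma(w)<\sigma_0$, fix $L\ge1$, and define*
$$\hat f(k)=\hat w(k)_+1_{|k|\le L/\sqrt\varepsilon}-\hat w(k)_-1_{|k|\le1/\sqrt\varepsilon}.\tag{15}$$
*Then $\log\mathcal Z_N(f)\le C(1+m_+)^j$ for $N\le2N_*$. If $\hat w\ge0$, the exponent $j$ can be replaced by $1$.*

*Proof.* The bounds of §1.5 give, for small $\varepsilon$,
$$\varepsilon\varrho\sum|\hat f|\le C,\qquad\varepsilon\varrho\sum\hat f_-\le C_0\sigma_0,\qquad\sqrt{\varepsilon\varrho}\sum|\hat f(k)|\sqrt{b_k}\le C.\tag{16}$$
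By Jensen's inequality in time and (8), $\mathcal Z_N(f)\le\mathbb E[1_\Omega e^{-W[f](X)}]$.

By (1), (10) and (16), we always have $-W[f]\le C_0\sigma_0N_*+C\log(1/\varepsilon)$. Also $\mathbb P(\tau>3\varrho)\le e^{-cN_*}$ with an absolute constant $c$. So for small $\sigma_0$ it suffices to consider $\Omega_1=\Omega\cap\{\tau\le3\varrho\}$.

*Step 1: entropy.* Let $\mathbb Q$ be the probability measure proportional to $1_{\Omega_1}e^{-W[f]}\,\mathbb P$. Put $S=1+H(\mathbb Q|\mathbb P)$, which is finite. Then
$$\log\mathbb E[1_{\Omega_1}e^{-W[f]}]=1-S-\mathbb E_{\mathbb Q}W[f].\tag{17}$$

On $\Omega_1$ we have $|\zeta|\le3\varrho$. The Bernstein and Hoeffding inequalities, with (9), therefore give $\mathbb E[1_{\Omega_1}e^{c|\xi|^2/(\varepsilon\varrho)}]\le C_0$ for $\xi=\zeta$ and for each $\xi=\eta_k$, with $c$ absolute. The entropy inequality $\mathbb E_{\mathbb Q}F\le H(\mathbb Q|\mathbb P)+\log\mathbb E[1_{\Omega_1}e^F]$ yields
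$$\mathbb E_{\mathbb Q}\big(\zeta^2+|\eta_k|^2\big)\le C_0\varepsilon\varrho S,\qquad\mathbb E_{\mathbb Q}|\zeta|^j\le C_0\varepsilon\varrho^{j-1}S\le C_0S.\tag{18}$$

By Talagrand's inequality and $|p|^2c_p\le1$, we can extend $\mathbb Q$ so that $u=Y+h$, where $Y$ has the original Gaussian law of $v$, and
$$\mathbb E_{\mathbb Q}D^2\le2S,\qquad D:=\|\nabla h\|_2 .$$
The zero mode of $u$ is included in $h$. Write $a=\|h\|_2$.

*Step 2: the mass constraint.* Let $M^*=\sup_R|\sum_{|p|\le R}(|Y_p|^2-c_p)|$. By Doob's inequality, each moment of $M^*$ is bounded uniformly in $\varepsilon$. The identity $\|u\|_2^2=\varrho+m_N+\zeta$ gives
$$a^2\le m_++|\zeta|+M^*+2|\langle Y,h\rangle|.$$
Summation by parts shows that for every $\ell>0$,
$$\sum_p\frac{|Y_p|^2}{1+|p|^2/\ell^2}\le M^*+\sum_{p\ne0}\frac{|p|^{-2}}{1+|p|^2/\ell^2}\le M^*+C_0\ell^{2/(j-1)}.$$
If $D=0$, then $\langle Y,h\rangle=0$. Otherwise take $\ell=D/a$. Cauchy–Schwarz gives $|\langle Y,h\rangle|^2\le2a^2(M^*+C_0\ell^{2/(j-1)})$, and hence
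$$a^2\le C_0\big(m_++|\zeta|+M^*+(D/a)^{2/(j-1)}\big).$$
In both cases, $a^{2j}\le C_0\big((m_++|\zeta|+M^*)^j+D^2\big)$. Therefore
$$\mathbb E_{\mathbb Q}a^{2j}\le C_0(S+m_+^j).\tag{19}$$

*Step 3: the energy.* Write $r_k=\rho_k(Y)+y_k$, where
$$y_k=(2\operatorname{Re}\bar Yh)_k+\rho_k(h)+\eta_k .$$
Let $\Phi=f*|Y|^2$. Expand the square in (10) and use $\mathbb E_{\mathbb Q}|\rho_k(Y)|^2=b_k$ for $k\ne0$. This gives
$$-\mathbb E_{\mathbb Q}W[f]\le C+\mathbb E_{\mathbb Q}|\langle\Phi,y\rangle|+\tfrac12\mathbb E_{\mathbb Q}\sum\hat f_-(k)|y_k|^2 .\tag{20}$$
Fix a small $\lambda>0$. There are three groups of terms.

*(i) Terms containing $\eta$.* By (16) and (18),
$$\mathbb E_{\mathbb Q}|\langle\Phi,\eta\rangle|\le C\sqrt S,\qquad\mathbb E_{\mathbb Q}\sum\hat f_-|\eta_k|^2\le C_0\sigma_0S.$$

*(ii) Terms containing both $Y$ and $h$.* By (3), the variable $\Xi=1+\|\Phi\|_{H^s}+\|Y\|_{W^{-s,d/s}}$ has bounded moments. Use (2), the inequality $s\le\min(\beta/2,3/4)$, the embedding $H^{3/4}\subset L^4$, and interpolation. We get
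$$|\langle\Phi,\bar Yh\rangle|+|\langle\Phi,|h|^2\rangle|+\sum|\hat f||(\bar Yh)_k|^2\le C\Xi^2(1+\|h\|_{H^{3/4}}^2)\le\lambda D^2+C_\lambda\Xi^8(1+a^2).$$
By Hölder's inequality and (19), the expectation is at most $2\lambda S+C_\lambda(S^{1/j}+m_+)$.

*(iii) The quartic term.* Sobolev embedding and interpolation give
$$\sum_{k\ne0}|k|^{-\beta}|\rho_k(h)|^2\le C_0\|h\|_{L^{4d/(d+\beta)}}^4\le C_0\big(a^4+a^{4-d+\beta}D^{d-\beta}\big).$$
If $d=3$, then $\hat f_-(k)\le\sigma_0|k|^{-2}$ outside a fixed finite set. Since $|\rho_k(h)|\le a^2$,
$$\sum\hat f_-|\rho_k(h)|^2\le C_0\sigma_0(a^6+D^2)+Ca^4 .$$
If $d=2$, the same sum is at most $\lambda D^2+C_\lambda(a^4+a^{2+4/\beta})$, and both exponents are smaller than $2j$. In either dimension, (19) bounds its expectation by $C_0(\sigma_0+\lambda)S+C_\lambda(1+m_+)^j$.

Inserting (i)–(iii) into (20) and using Young's inequality gives
$$-\mathbb E_{\mathbb Q}W[f]\le C_0(\sigma_0+\lambda)S+C_\lambda(1+m_+)^j .$$
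Choose $\sigma_0$ and $\lambda$ with $C_0(\sigma_0+\lambda)\le1$, and use (17). If $\hat w\ge0$, group (iii) is absent and the bound is linear in $m_+$. $\square$

**Proposition 6.** *There is $\sigma_1>0$ such that, for admissible $w$ with $\sigma(w)<\sigma_1$ and for $0\le N\le2N_*$,*
$$\log\mathcal Z_N(w)\le C(1+|m_N|+m_+^j).$$
*The last term can be omitted if $\hat w\ge0$.*

*Proof.* The case $N=0$ follows from (1). For $N\ge1$, define $f$ by (15). By (6), it suffices to bound $\mathcal Z_N(2f)$ and $\mathcal Z_N(2(w-f))$. Lemma 5 bounds the first if $2\sigma_1\le\sigma_0$.

For the second, (12) gives
$$|\hat w-\hat f|\le2[w]\hat B_L+2b'\hat B_1,\qquad b'=\sup_{|k|>1/\sqrt\varepsilon}|k|^\beta\hat w(k)_- .$$
For small $\varepsilon$ we have $b'\kappa\le C_0\sigma_1$. Choose $\sigma_1$ so that $8b'\kappa\le\delta_0$. Then choose $L=L(w)$ so that $8[w]\kappa L^{-\gamma}\le\delta_0$. By (1), (11), Cauchy–Schwarz on path space and Lemma 4,
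$$\mathcal Z_N(2(w-f))\le C(1+N_*/N).$$
This is bounded if $N\ge N_*/2$. Otherwise $|m_N|\ge\varrho/2$, and $\log N_*\le C\varrho\le2C|m_N|$. $\square$

## 4. Removing the imaginary-time evolution

The next lemma plays the role of the Weyl commutator estimate in [FR], with density modes in place of Weyl operators. Its proof is a standard double commutator argument.

**Lemma 7.** *For $0\le t\le1$,*
$$\mathbf M\big[|r_k(\omega(t))-r_k(\omega(0))|^2\big]\le4\varepsilon^3N|k|^2 .$$

*Proof.* Let $F$ be the real or imaginary part of $r_k$. Let $F_{ab}$ be its matrix in an eigenbasis of $T$, with eigenvalues $e_a$. Then
$$\begin{aligned}Z_+\mathbf M\big[|F(\omega(t))-F(\omega(0))|^2\big]&=2\operatorname{Tr}\big(F[F,e^{-tT}]e^{-(1-t)T}\big)\\&=2\sum_{a,b}|F_{ab}|^2e^{-e_a}\big(1-e^{-t(e_b-e_a)}\big)\\&\le t\operatorname{Tr}\big([F,[T,F]]e^{-T}\big),\end{aligned}$$
where we used $1-e^{-x}\le x$. Finally, $[F,[T,F]]=2\varepsilon|\nabla F|^2\le2\varepsilon^3N|k|^2$. $\square$

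Define
$$I=2\int_0^{1/2}W[w](\omega(t))\,dt,\qquad U_R(X)=\frac12\sum_{0<|k|\le R}\hat w(k)\big(|r_k(X)|^2-b_k^0\big).$$

**Lemma 8.** *If $w$ is admissible and $m_N\to m$, then*
$$\lim_{R\to\infty}\limsup_{\varepsilon\to0}\mathbf M\big[|I-U_R(\omega(0))|\big]=0 .$$

*Proof.* Split $w=w_{\rm lo}+f+w_{\rm hi}$ according to the frequency ranges $|k|\le R$, $R<|k|\le L/\sqrt\varepsilon$, and $|k|>L/\sqrt\varepsilon$.

*Low frequencies.* By (10), $W[w_{\rm lo}]=U_R+o(1)$ uniformly. By (8), (9) and Lemma 2, each $r_k(\omega(t))$ with $k\neq0$ is bounded in $L^2(\mathbf M)$. Since $\varepsilon^3N\to0$, Lemma 7 gives $U_R(\omega(t))-U_R(\omega(0))\to0$ in $L^1(\mathbf M)$, uniformly in $t$.

*High frequencies.* Apply (7), (11), (12) and Lemma 4 to $\pm cL^\gamma w_{\rm hi}$. This gives
$$\mathbf M\Big[\exp\Big(\pm cL^\gamma\int_0^{1/2}V[w_{\rm hi}](\omega(t))\,dt\Big)\Big]\le C_0,$$
with $c>0$ independent of $L$. Together with (1), this bounds the $L^1$ norm of the contribution of $w_{\rm hi}$ by $C(L^{-\gamma}+L^{-\beta})$, with $C$ independent of $L$.

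*Middle frequencies.* By (8), it suffices to bound $\mathbb E[1_\Omega|W[f](X)|]$. The event $\{\tau<\varepsilon N/2\}$ is negligible, since its probability is at most $e^{-cN}$ and $\|W[f]\|_\infty$ grows polynomially in $1/\varepsilon$. We work on its complement in $\Omega$.

Given $\psi$, terms of $V[f](X)$ with disjoint index pairs are independent. So the conditional variance is at most
$$\varepsilon^4N^3\int|\psi|^2(f*|\psi|^2)^2+\varepsilon^4N^2\int|\psi|^2(f^2*|\psi|^2).$$
We have $|\psi|^2\le2|u|^2/(\varepsilon N)$ and $\||u(x)|^2\|_{L^2(\mathbb P)}\le C\varrho$. By (4) and hypercontractivity,
$$\|(f*|u|^2)(x)\|_{L^4(\mathbb P)}^2\le C\sum_k|\hat f(k)|^2(b_k+c_k)\le C .$$
So the expected conditional variance is at most $C(\varepsilon\varrho+\varepsilon^2\varrho^2\|f\|_2^2)$. This tends to zero, because $\|f\|_2^2\le C$ if $d=3$ and $\|f\|_2^2\le CL^2/\varepsilon$ if $d=2$.

The conditional mean of $V[f](X)$ is
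$$\frac{\varepsilon^2N(N-1)}{\tau^2}\cdot\frac12\sum_k\hat f(k)|\rho_k(u)|^2 .$$
The first factor is $1+O(N^{-1/2})$ in $L^2$. By Lemma 2(c), the second is within $o_R$ of $E[f]$ in $L^2$, and $E[f]=O(\log(1/\varepsilon))$. Thus
$$\limsup_{\varepsilon\to0}\mathbb E[1_\Omega|W[f](X)|]\le o_R .$$

To conclude, let $\varepsilon\to0$, then $L\to\infty$, then $R\to\infty$. $\square$

We now transfer estimates on path weights to density matrices. Let $F$ be a real functional of paths on $[0,1/2]$ that is invariant under relabelling. Let $K_F$ be the operator on $L^2_{\rm sym}$ whose kernel is the integral of $F$ against the unnormalised bridge measure of duration $1/2$. In particular, $K_1=e^{-T/2}$.

**Lemma 9.** *For two such functionals $F,F'\in L^4(\mathbf M)$ and for $\|J\|_{\rm HS}\le1$,*
$$\frac{|\operatorname{Tr}(\Theta(J)K_FK_{F'}^*)|}{Z_+}\le A_N\Big(\frac{\|K_{F^2}\|_{\rm HS}\|K_{F'^2}\|_{\rm HS}}{Z_+}\Big)^{1/2}\le A_N\|F\|_{L^4(\mathbf M)}\|F'\|_{L^4(\mathbf M)}.$$

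*Proof.* Let $\tilde J$ have kernel $|J(x;y)|$, so that $\|\tilde J\|_{\rm HS}\le1$. The trace is bounded in absolute value by $\operatorname{Tr}(\Theta(\tilde J)K_{|F|}K_{|F'|}^*)$. This is the integral of $|F|\otimes|F'|$ against a positive measure on pairs of paths. By Cauchy–Schwarz, it is at most
$$\operatorname{Tr}\big(\Theta(\tilde J)K_{F^2}K_1\big)^{1/2}\operatorname{Tr}\big(\Theta(\tilde J)K_1K_{F'^2}^*\big)^{1/2}.$$
The definition of $A_N$, applied to $\tilde J^*$ and $\tilde J$, gives the first inequality. The second follows from invariance under time reversal:
$$\|K_{F^2}\|_{\rm HS}^2=Z_+\mathbf M\big[F^2(\omega)F^2(\omega(1-\cdot))\big]\le Z_+\mathbf M[F^4].\qquad\square$$

## 5. Proofs of the theorems

### Proof of Theorem 1

Take $\sigma_*=\sigma_1/5$. Put $F=e^{-I/2}$, so that $K_FK_F^*=e^{-T-W[w]}$. By (7) and Proposition 6,
$$\mathbf M[F^5]\le\mathcal Z_N(5w)^{1/2}\le C.$$

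*Step 1: reduction to the free state.* Let $\phi_\ell(x)=\min(e^{-x/2},\ell)$, which is bounded and Lipschitz. Put $\phi=\phi_\ell\circ U_R$ and $F'=\phi(\omega(0))$. Then $K_{F'}K_{F'}^*=\phi e^{-T}\phi$.

The fifth moment bound gives $\|F-\phi_\ell(I)\|_{L^4}^4\le C/\ell$. For fixed $\ell$, Lemma 8 gives
$$\lim_{R\to\infty}\limsup_{\varepsilon\to0}\|\phi_\ell(I)-F'\|_{L^4(\mathbf M)}=0 .\tag{21}$$
By Lemma 3, $A_N$ is bounded. Apply Lemma 9 to both terms of $K_{F-F'}K_F^*+K_{F'}K_{F-F'}^*$. We obtain
$$\lim_{\ell\to\infty}\limsup_{R\to\infty}\limsup_{\varepsilon\to0}\sup_{\|J\|_{\rm HS}\le1}Z_+^{-1}\big|\operatorname{Tr}\Theta(J)\big(e^{-T-W[w]}-\phi e^{-T}\phi\big)\big|=0 .\tag{22}$$

*Step 2: the limit for fixed $\ell$ and $R$.* Write $\Psi=\psi^{\otimes N}$, and let $\varphi=\phi_\ell(\mathcal W_R(u))$, which is a random scalar. By Lemma 1,
$$Z_+^{-1}\operatorname{Tr}\big(\Theta(J)\phi e^{-T}\phi\big)=\mathbb E\big[1_\Omega\langle\phi\Psi,\Theta(J)\phi\Psi\rangle\big].\tag{23}$$
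By (9), $1_\Omega\eta_k\to0$ in $L^2$. Hence $U_R(X)-\mathcal W_R(u)\to0$ in probability on $\Omega$, and
$$\mathbb E\big[1_\Omega\|(\phi-\varphi)\Psi\|^2\big]=\mathbb E\big[1_\Omega|\phi(X)-\varphi|^2\big]\to0 .$$

For $\|J\|_{\rm HS}\le1$, Lemma 1 and pointwise comparison of kernels give
$$\mathbb E\big[1_\Omega\|\Theta(J)\phi\Psi\|^2\big]=Z_+^{-1}\|\Theta(J)\phi e^{-T/2}\|_{\rm HS}^2\le\ell^2Z_+^{-1}\|\Theta(\tilde J)e^{-T/2}\|_{\rm HS}^2\le\ell^2A_N^2 .$$
Similarly, $\mathbb E[1_\Omega\|\Theta(J)^*\Psi\|^2]\le A_N^2$. By Cauchy–Schwarz we may therefore replace both factors $\phi$ in (23) by $\varphi$, with an error that is $o(1)$ uniformly in $J$. The result is
$$\mathbb E\Big[1_\Omega\,\varphi^2\,\frac{\varepsilon^nN!}{(N-n)!\,\tau^n}\,\langle u^{\otimes n},Ju^{\otimes n}\rangle\Big].$$
The fraction tends to $1$ in $L^2$. The variable $\varphi$ is bounded and tends to $\phi_\ell(\mathcal W_R(u^0))$ in probability. By Lemma 2(b), (23) converges, uniformly in $J$, to
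$$\operatorname{Tr}\Big(J\int|u^{\otimes n}\rangle\langle u^{\otimes n}|\,\phi_\ell(\mathcal W_R)^2\,d\nu_m\Big).\tag{24}$$

*Step 3: removing $R$ and $\ell$.* By (8) and (21),
$$\int\phi_\ell(\mathcal W)^4d\nu_m=\lim_{R\to\infty}\lim_{\varepsilon\to0}\mathbf M[F'^4]\le\limsup_{\varepsilon\to0}\mathbf M[F^4]\le C.$$
Monotone convergence gives $e^{-\mathcal W}\in L^2(\nu_m)$. It follows that $\phi_\ell(\mathcal W_R)^2\to e^{-\mathcal W}$ in $L^2(\nu_m)$ as $R\to\infty$ and then $\ell\to\infty$.

By the bound in Lemma 2(b), (24) tends to $\operatorname{Tr}(JG^{(n)}(m))$, uniformly for $\|J\|_{\rm HS}\le1$. Together with (22) and duality, this proves the convergence. Finally, $G^{(0)}(m)>0$ by Lemma 2(a). $\square$

### Proof of Theorem 2

Write the sum as an integral over $m\ge-\varrho$, with $N=\lfloor(m+\varrho)/\varepsilon\rfloor$. By Theorem 1 the integrand converges for almost every $m$, so it remains to dominate it. The first inequality of Lemma 9 with $F=F'=e^{-I/2}$, together with Lemma 3, gives
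$$\|G_N^{(n)}\|_{\rm HS}\le C\pi_N^{1/4}(1+m_+)^n\mathcal Z_N(2w)^{1/2}.\tag{25}$$

In case 1, only terms with $m_N\le K+1$ occur. Proposition 6 bounds the integrand by $C\pi_N^{1/4}e^{C|m|}$. Lemma 3 with large $\lambda$ then gives an integrable majorant.

In case 2, Proposition 6 bounds (25) by $Ce^{C|m_N|}$ when $N\le2N_*$. For $N>2N_*$, write
$$w=\frac g{\Gamma(\alpha/2)}\int_0^\infty r^{\alpha/2-1}e^{-\mu^2r}(\mathsf p_r-1)\,dr .$$
Given $\delta>0$, the integral over sufficiently small $r$ is at least $-\delta$. The remaining part is smooth and has nonnegative Fourier coefficients. Hence
$$V[w]\ge-\tfrac12\delta(\varepsilon N)^2-C_\delta\varepsilon^2N .$$
In this range $\varepsilon N\le2m_N$ and $|E[w]|\le C\varrho\le Cm_N$. Thus $\mathcal Z_N(2w)\le\exp(4\delta m_N^2+C_\delta m_N)$. For small $\delta$, the Gaussian decay of $\chi$ gives an integrable majorant. $\square$

### Proof of Theorem 3

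Let $\ell=\lceil\varepsilon^{-1/2}\rceil$ and $h=\ell^{-3/2}\sum_{p\in\{1,\dots,\ell\}^3}e^{ip\cdot x}$. Then $\|h\|_2=1$, $\|\nabla h\|_2^2\le3\ell^2$, and $\rho_k(h)\ge1/8$ for $|k|_\infty\le\ell/2$. Since $N\asymp\varepsilon^{-3/2}$,
$$\langle h^{\otimes N},(T+V[w])h^{\otimes N}\rangle\le C_0N-cg\,\varepsilon^{-(2-\alpha)/2}N,$$
with $c>0$ independent of $g$. Moreover, $\log Z_+\le C_0N$ and $|E[w]|\le g\varrho^2=o(N)$. Keeping only the lowest eigenvalue in the trace gives
$$\log\mathcal Z_N(w)\ge\big(cg\,\varepsilon^{-(2-\alpha)/2}-C_0-o(1)\big)N .$$
Under either hypothesis, this is at least $N$ for small $\varepsilon$. $\square$
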